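\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\ir}{\mathrm{i}}
\newcommand{\er}{\mathrm{e}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Plane waves, boundary layers, and P\'olya's conjecture for polyharmonic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Dirichlet eigenvalues of $(-\Delta)^m$ on an open set $\Omega\subset\R^d$ of finite measure. The generalized P\'olya conjecture says that their counting function never exceeds the leading term of Weyl's law. We prove it, for every $\Omega$ and every eigenvalue, whenever $m\ge 1000\,d^{3/2}$. In each dimension this settles the conjecture for all but finitely many orders. The bound remains true after a boundary layer, of width proportional to $m$ wavelengths, is removed from the volume of $\Omega$. The low orders, among them the Laplacian and the clamped plate, are not covered.
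\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge2$, be an open set of finite measure, and let $m$ be a positive integer. The operator $(-\Delta)^m$ with Dirichlet conditions is defined in $L^2(\Omega)$ by the closure of the form
\[
\|\nabla^m u\|^2=\int_{\R^d}|\xi|^{2m}|\widehat u(\xi)|^2\,\dr\xi\,,\qquad u\in C_0^\infty(\Omega)\,.
\]
Its spectrum consists of eigenvalues $0<\lambda_1^{(m)}\le\lambda_2^{(m)}\le\dots$. Their \emph{counting function}
\[
N_m(\lambda;\Omega):=\#\{k:\lambda_k^{(m)}(\Omega)<\lambda\}
\]
obeys Weyl's law
\begin{equation}\label{eq:weyl}
N_m(\lambda;\Omega)\sim C_d\,|\Omega|\,\lambda^{d/2m}\quad\text{as }\lambda\to\infty\,,\qquad C_d:=\frac{\omega_d}{(2\pi)^d}\,,
\end{equation}
where $\omega_d$ is the volume of the unit ball.

For $m=1$, P\'olya conjectured that the right-hand side of \eqref{eq:weyl} is an upper bound for every $\lambda$, and he proved this for tiling domains \cite{Pol}. The same statement for arbitrary $m$ is known as the \emph{generalized P\'olya conjecture}, see \cite{KKT}. On a given domain the case $m=1$ implies all the others. The conjecture therefore holds for tiling domains, for certain products \cite{Lap}, for balls \cite{FLPS1}, and for annuli \cite{FLPS2}. It fails for small fractional orders \cite{KLS}.

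The results for general domains all lose a constant factor. Levine and Protter \cite{LevPro} extended the inequality of Berezin and Li--Yau \cite{Ber,LiYau} to higher orders (see also \cite{Lap}), which gives
\begin{equation}\label{eq:LP}
\lambda_k^{(m)}(\Omega)\ge\frac{d}{d+2m}\left(\frac{k}{C_d|\Omega|}\right)^{2m/d}.
\end{equation}
The conjecture is that the factor $d/(d+2m)$ can be omitted. Lower order terms have been added to \eqref{eq:LP} in many papers, see \cite{CQW} and, recently, \cite{JiLuo}. For the Laplacian, the Li--Yau bound on individual eigenvalues is improved in \cite{WanXie}, and large eigenvalues of Lipschitz domains are treated, with an arbitrarily small loss, in \cite{JiaLin}. We are not aware of any pair $(d,m)$ with $d\ge2$ for which the conjecture was known on all domains.

In this paper we prove the conjecture for all $m\ge1000\,d^{3/2}$, with no assumptions on the regularity or topology of $\Omega$, and with a negative second term, see Theorem~\ref{thm:main} and Corollary~\ref{cor:eig}. We are unable to treat the remaining orders. In particular, P\'olya's original conjecture is not proved here.

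Our argument bears some resemblance to the approach of Benguria, Levitin and Parnovski \cite{BLP}. Following Filonov \cite{Fil}, they test the Laplacian on plane waves with frequencies on a single sphere. The inner product of two such waves is a value of the Fourier transform of the characteristic function of $\Omega$, and they find zeros of this transform by averaging over directions. This controls two or three plane waves at a time. We use all directions at once, on each hyperplane section of the domain. The resulting Gram operator is not diagonal, but an oscillation argument bounds the number of eigenvalues by its trace plus an error. The trace is an average over directions, and it gives exactly the Weyl constant. The error is governed by the Fourier transform of a smoothed characteristic function and is of surface order. For large $m$ the relevant functions are exponentially small in a wide boundary layer, and the volume of that layer pays for the error.

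Several other ingredients are classical. The oscillation argument is the matrix Pr\"ufer method, see \cite[Chapter~10]{Atk} and \cite{GohKre}. Operator-valued problems in one variable were used to obtain sharp spectral bounds in \cite{LapWei}, and bounds on the number of eigenvalues in \cite{LRS}. We also use the Birman--Schwinger principle, a lemma of Kneser \cite{Kne} on parallel sets, and a heat kernel estimate as in \cite{Led}. Proofs are included.

The paper is arranged as follows. Section~\ref{sec:statements} states the conjecture and the results, and Section~\ref{sec:motivation} contains elementary facts and examples. In Section~\ref{sec:estimates} we prove a counting estimate for a second order form. Section~\ref{sec:geometry} deals with parallel sets. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and two technical Lemmas are postponed to Section~\ref{sec:lemmas}.

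We use the following notation. The measure of a set $S$ is $|S|$, and its characteristic function is $\chi_S$. The Fourier transform is unitary. We write $\|\cdot\|$ for the norm in $L^2$ or in an abstract Hilbert space, and $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm. The array of all $d^j$ derivatives of order $j$ is $\nabla^ju$, and $|\nabla^j u|$ is its Euclidean length. We put $n=d-1$ and split the variables as $x=(t,y)$ and $\xi=(\tau,\eta)$, with $y,\eta\in\R^n$. Finally,
\[
Q(u):=\|\nabla u\|^2-\|u\|^2\,.
\]

\section{Conjecture and statements}\label{sec:statements}

\begin{defn}
Let $\delta(x):=\dist(x,\R^d\setminus\Omega)$ for $x\in\R^d$. The \emph{inner parallel set} of $\Omega$ at distance $r>0$ is $\Omega_r:=\{x:\delta(x)>r\}$.
\end{defn}

\begin{conj}[generalized P\'olya conjecture]\label{conj:polya}
For every open $\Omega\subset\R^d$ of finite measure and every $\lambda>0$,
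\[
N_m(\lambda;\Omega)\le C_d\,|\Omega|\,\lambda^{d/2m}\,.
\]
\end{conj}

Our main result is

\begin{thm}\label{thm:main}
Let $d\ge2$, and let $m\ge1000\,d^{3/2}$ be an integer. Then for every open $\Omega\subset\R^d$ of finite measure and every $\lambda>0$,
\begin{equation}\label{eq:main}
N_m(\lambda;\Omega)\le C_d\,|\Omega_r|\,\lambda^{d/2m}\,,\qquad\text{where }r=\frac{m}{25}\,\lambda^{-1/2m}\,.
\end{equation}
In particular, Conjecture~\ref{conj:polya} holds for these $m$.
\end{thm}

In terms of eigenvalues, we have

\begin{cor}\label{cor:eig}
Under the same assumptions, for every $k\ge1$,
\begin{equation}\label{eq:eig}
\bigl(\lambda_k^{(m)}(\Omega)\bigr)^{1/2m}\ge 2\pi\left(\frac{k}{\omega_d|\Omega|}\right)^{1/d}+\frac{m}{25}\left(\frac{\omega_d}{|\Omega|}\right)^{1/d}.
\end{equation}
\end{cor}

\begin{proof}
Let $\lambda>\lambda_k^{(m)}$. By \eqref{eq:main}, $k\le C_d|\Omega_r|\lambda^{d/2m}$, so $\Omega_r$ is not empty. Its $r$-neighbourhood lies in $\Omega$, and the Brunn--Minkowski inequality gives $|\Omega_r|^{1/d}+\omega_d^{1/d}r\le|\Omega|^{1/d}$. Multiply by $\lambda^{1/2m}$ and let $\lambda$ decrease to $\lambda_k^{(m)}$.
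\end{proof}

The result extends to fractional orders and to buckling problems of the form $(-\Delta)^su=\Lambda(-\Delta)^lu$. For real $s>l\ge0$, let $\Lambda_k^{(s,l)}(\Omega)$ be the $k$-th min-max value on $C_0^\infty(\Omega)$ of the quotient
\[
\int|\xi|^{2s}|\widehat u|^2\,\dr\xi\Big/\int|\xi|^{2l}|\widehat u|^2\,\dr\xi\,.
\]
Lemma~\ref{lem:order} below gives

\begin{cor}\label{cor:general}
If $m:=\lfloor s\rfloor\ge1000\,d^{3/2}$ and $0\le l<s$, then $\bigl(\Lambda_k^{(s,l)}(\Omega)\bigr)^{1/(2s-2l)}$ is at least the right-hand side of \eqref{eq:eig}.
\end{cor}

\begin{remark}
By \eqref{eq:weyl}, the constant $C_d$ in \eqref{eq:main} is optimal for every $\Omega$. On a smooth bounded domain, removing the layer subtracts a term of order $m|\partial\Omega|\lambda^{(d-1)/2m}$, where $|\partial\Omega|$ is the surface area. The linear growth in $m$ is also optimal, see Example~\ref{ex:ball}. The numbers $1000$ and $25$ have not been optimized.
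\end{remark}

\section{Motivation and elementary cases}\label{sec:motivation}

A change of variables gives the first Lemma, which shows that \eqref{eq:main} is invariant under dilations.

\begin{lem}\label{lem:scaling}
For $\alpha>0$ we have $N_m(\lambda;\alpha\Omega)=N_m(\alpha^{2m}\lambda;\Omega)$ and $(\alpha\Omega)_{\alpha r}=\alpha\Omega_r$.
\end{lem}

The second one is the standard comparison of different orders.

\begin{lem}\label{lem:order}
If $m\le s$ and $0\le l<s$, then $\bigl(\Lambda_k^{(s,l)}\bigr)^{1/(s-l)}\ge\bigl(\lambda_k^{(m)}\bigr)^{1/m}$.
\end{lem}

\begin{proof}
If $\|u\|=1$, then $M(a)=\log\int|\xi|^{2a}|\widehat u|^2\,\dr\xi$ is convex and $M(0)=0$. Hence $(M(s)-M(l))/(s-l)\ge M(s)/s\ge M(m)/m$, and we apply the min-max principle.
\end{proof}

\begin{exam}[\bfseries A ball]\label{ex:ball}
Fix a non-zero smooth function $g$ with compact support in the unit ball $B$. Its $m$-th convolution power is supported in $mB$, so
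\[
\bigl(\lambda_1^{(m)}(mB)\bigr)^{1/2m}\le\frac{\bigl\||\xi|\,\widehat g\bigr\|_{L^{2m}}}{\|\widehat g\|_{L^{2m}}}\,.
\]
The right-hand side has a finite limit as $m\to\infty$. Thus $(\lambda_1^{(m)}(B))^{1/2m}=O(m)$ in each dimension, and $m/25$ in \eqref{eq:eig} cannot be replaced by a quantity growing faster than $m$.
\end{exam}

\begin{exam}[\bfseries An interval]\label{ex:interval}
In dimension one the plane waves of unit frequency are $\er^{\pm\ir t}$. The number $1$ is a Dirichlet eigenvalue of the Laplacian on $(0,b)$ exactly when they are orthogonal there, that is, when $\widehat{\chi_{(0,b)}}(2)=0$. We can therefore find $N_1(1;(0,T))$ by letting $b$ grow from $0$ to $T$ and counting these events. The relative phase of the two waves turns through $2T$ in total, and each event needs a full turn. Hence $N_1(1;(0,T))\le T/\pi$.
\end{exam}

\begin{remark}[\bfseries Plane waves and averaging]\label{rem:waves}
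In \cite[Lemma~3.4 and Remark~3.9]{BLP}, two plane waves are decoupled by placing the difference of their frequencies at a zero of $\widehat{\chi_\Omega}$. Such a zero is found by averaging over directions in \cite[Lemma~6.1]{BLP}. Plane waves and an average over directions also appear when we continue Example~\ref{ex:interval}.

Parametrize a hemisphere by $\eb=(Y(\eta),\eta)$, where $|\eta|<1$ and $Y(\eta)=\sqrt{1-|\eta|^2}$. Let $\phi^2$ be a smoothed characteristic function. On the hyperplane with first coordinate $t$, weighted by $\phi^2$, the waves $(2\pi)^{-n/2}Y^{1/2}\er^{\ir\eb\cdot x}$ have a Gram operator $B(t)$ with kernel
\[
(2\pi)^{-n/2}\,Y(\eta)^{1/2}\;\widehat{\phi^2(t,\cdot)}(\eta-\eta')\;Y(\eta')^{1/2}\,.
\]
If the waves were orthogonal, we could apply Example~\ref{ex:interval} to each direction separately and add the results. Lemma~\ref{lem:osc} below shows that the sum, that is the trace, is an upper bound even without orthogonality. The trace is an average over directions:
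\begin{equation}\label{eq:average}
\frac1\pi\int_\R\tr B(t)\,\dr t=\frac{1}{\pi(2\pi)^{n}}\int_{\R^d}\phi^2\,\dr x\int_{S^{d-1}\cap\{e_1>0\}}e_1^2\,\dr\eb=C_d\int_{\R^d}\phi^2\,\dr x\,.
\end{equation}
\end{remark}

\section{Some estimates for the second order form}\label{sec:estimates}

The order $m$ plays no role in this Section. We prove the following

\begin{thm}\label{thm:second}
Let $\psi:\R^d\to[0,\pi/2]$ be a compactly supported Lipschitz function with $|\nabla\psi|\le\beta\chi_S$ almost everywhere, where $\beta>0$ and $|S|<\infty$. Let $V\in L^1(\R^d)$ satisfy $0\le V\le1/8$. Suppose that every non-zero element $u$ of a finite-dimensional subspace $E\subset H^1(\R^d)$ vanishes on $\{\psi<\pi/2\}$ and satisfies
\begin{equation}\label{eq:hyp}
Q(u)<\int V|u|^2\,\dr x\,.
\end{equation}
Then
\begin{equation}\label{eq:second}
\dim E\le C_d\int\sin^2\psi\,\dr x+30\,C_d\,d^{3/4}\beta^{3/2}|S|+2\int V\,\dr x\,.
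\end{equation}
\end{thm}

We begin with an operator version of Example~\ref{ex:interval}.

\begin{lem}\label{lem:osc}
Let $\hh$ and $\kk$ be separable Hilbert spaces, and let $J=[t_0,t_1]$. Let $\Gamma(t):\kk\to\hh$, $t\in J$, be a measurable family of operators with $\int_J\|\Gamma\|_\HS^2\,\dr t<\infty$. For $p\in L^2(J;\kk)$ put $w_p(t)=\int_{t_0}^t\Gamma p\,\dr t'$. Suppose that every non-zero $p$ in a finite-dimensional subspace $\mathcal E\subset L^2(J;\kk)$ satisfies
\begin{equation}\label{eq:oschyp}
w_p(t_1)=0\,,\qquad\int_J\|p\|^2\,\dr t<\int_J\|\Gamma^*w_p\|^2\,\dr t\,.
\end{equation}
Then
\[
\dim\mathcal E\le\frac1\pi\int_J\|\Gamma(t)\|_\HS^2\,\dr t\,.
\]
\end{lem}

\begin{proof}
Let $\Pi_j$ be finite rank orthogonal projections in $\hh$ converging strongly to the identity. Replacing $\Gamma$ by $\Pi_j\Gamma$ replaces $w_p$ by $\Pi_jw_p$, and $\Gamma^*\Pi_jw_p\to\Gamma^*w_p$ in $L^2$ by dominated convergence. Since $\dim\mathcal E<\infty$, conditions \eqref{eq:oschyp} persist for large $j$. So we may assume that $\dim\hh<\infty$. Put $B=\Gamma\Gamma^*$. On the kernel of $\int_JB\,\dr t$ we have $\Gamma^*=0$ almost everywhere. Discarding this kernel, we may also assume that $\int_JB\,\dr t$ is positive definite.

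The operator $\mathcal Vp=\Gamma^*w_p$ is compact, with adjoint $\mathcal V^*q(t)=\Gamma(t)^*\int_t^{t_1}\Gamma q\,\dr t'$. The subspace $\mathcal N=\{p:w_p(t_1)=0\}$ has orthogonal complement $\{\Gamma^*c:c\in\hh\}$. By \eqref{eq:oschyp}, the restriction of $\mathcal V$ to $\mathcal N$ has at least $\dim\mathcal E$ singular values greater than one.

Let $1/\mu$, $0<\mu<1$, be such a singular value, let $p\in\mathcal N$ be a corresponding singular vector, and let $w=w_p$. Then $p=\mu^2\mathcal V^*\mathcal Vp+\Gamma^*c$ with a unique $c\in\hh$. In other words, $p=\mu\Gamma^*z$, where $z(t)=\mu\int_t^{t_1}Bw\,\dr t'+c/\mu$. Therefore
\[
w'=\mu Bz\,,\qquad z'=-\mu Bw\,,\qquad w(t_0)=w(t_1)=0\,.
\]
Let the unitary matrix $U_\mu(t)$ solve $U_\mu'=\ir\mu BU_\mu$, $U_\mu(t_0)=I$. Then $z\pm\ir w=U_{\pm\mu}z(t_0)$. Since $w(t_1)=0$, the vector $z(t_0)$ is fixed by the unitary matrix
\[
W(\mu):=U_{-\mu}(t_1)^*\,U_\mu(t_1)\,.
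\]
The linear map $p\mapsto z(t_0)$ is injective, so
\begin{equation}\label{eq:crossings}
\dim\mathcal E\le\sum_{0<\mu<1}\dim\ker(W(\mu)-I)\,.
\end{equation}

Differentiation in $\mu$ gives $\partial_\mu U_\mu(t_1)=\ir\,U_\mu(t_1)G(\mu)$, where $G(\mu)=\int_JU_\mu^*BU_\mu\,\dr t$. This matrix is positive definite. Indeed, $\langle G(\mu)c,c\rangle=0$ implies $BU_\mu c=0$, whence $U_\mu c\equiv c$, $Bc=0$, and $c=0$. Consequently
\[
-\ir\,W^*\partial_\mu W=G(\mu)+W^*G(-\mu)W
\]
is positive definite, and its trace equals $2\int_J\tr B\,\dr t$.

The unitary family $W(\mu)$ is real analytic, so its eigenvalues $\er^{\ir\gamma_j(\mu)}$ and an orthonormal basis of eigenvectors can be chosen analytic in $\mu$ \cite[Chapter~II]{Kat}. As $W(0)=I$, we take $\gamma_j(0)=0$. The derivatives $\gamma_j'$ are the diagonal entries of $-\ir W^*\partial_\mu W$ in this basis. Hence each $\gamma_j$ is strictly increasing, and $\sum_j\gamma_j(1)=2\int_J\tr B\,\dr t$. The right-hand side of \eqref{eq:crossings} counts the passages of the $\gamma_j$ through positive multiples of $2\pi$. It is therefore at most $\sum_j\gamma_j(1)/2\pi=\pi^{-1}\int_J\tr B\,\dr t$.
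\end{proof}

To apply the Lemma we need some operators in $L^2(\R^n_y)$. Define the Fourier multipliers
\begin{gather*}
Y=(1-|\eta|^2)_+^{1/2}\,,\qquad X=(|\eta|^2-1)_+^{1/2}\,,\\
P_1=\chi_{\{|\eta|<1\}}\,,\qquad P_2=1-P_1\,,\qquad P=\chi_{\{|\eta|^2<2\}}\,.
\end{gather*}
A negative power of $X$ or $Y$ is taken to be zero where that function vanishes. Put $\phi=\sin\psi$ and $\sigma=\cos\psi$. For fixed $t$ we regard $\phi$, $\sigma$ and $V$ as multiplication operators, and set
\[
T(t)=\sigma Y-Y\sigma\,,\qquad A(t)f=\bigl(T(t)f,\ \sqrt{2V}\,Pf\bigr)\in L^2(\R^n)\oplus L^2(\R^n)\,.
\]
These operators act on functions of $(t,y)$ for each $t$ separately. Densely defined products are identified with their bounded extensions.

\begin{lem}\label{lem:HS}
Let $D:=\frac54\,C_d\,d^{3/4}\beta^{3/2}|S|$. Then
\begin{align}
\int_\R\|Y^{1/2}\phi\|_\HS^2\,\dr t&=\pi C_d\int\phi^2\,\dr x\,,\label{eq:HS0}\\
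\int_\R\|Y^{1/2}\phi P_2\|_\HS^2\,\dr t&\le2D\,,\label{eq:HS1}\\
\int_\R\|AY^{-1/2}\|_\HS^2\,\dr t&\le24D+\int V\,\dr x\,,\label{eq:HS2}\\
\int_\R\|AX^{-1/2}\|_\HS^2\,\dr t&\le4D+\frac2\pi\int V\,\dr x\,.\label{eq:HS3}
\end{align}
\end{lem}

Identity \eqref{eq:HS0} is the average \eqref{eq:average}. The Lemma is proved in Section~\ref{sec:lemmas}.

\begin{proof}[Proof of Theorem~\ref{thm:second}]
For $u\in E$ put $u_1=P_1u$ and $u_2=P_2u$. Since $u$ vanishes on the open set $\{\psi<\pi/2\}$, we have
\begin{equation}\label{eq:support}
\sigma u=0\,,\qquad\phi\,\partial_tu=\partial_tu\,.
\end{equation}
The first identity gives $\|Yu\|^2=\|\phi Yu\|^2+\|Tu\|^2$. As $V\le1/8$, and $X\ge1$ for $|\eta|^2\ge2$, we also have
\[
\int V|u|^2\,\dr x\le2\int V|Pu|^2\,\dr x+\tfrac14\|Xu\|^2\,.
\]
Now $Q(u)=\|\partial_tu\|^2+\|Xu\|^2-\|Yu\|^2$. Hence \eqref{eq:hyp} implies, for $u\ne0$,
\begin{equation}\label{eq:step1}
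\|\partial_tu_1\|^2+\|\partial_tu_2\|^2+\tfrac34\|Xu\|^2<\|\phi Yu\|^2+2\|Au_1\|^2+2\|Au_2\|^2\,.
\end{equation}

We first remove the last term by a Birman--Schwinger argument. Let $H$ be the multiplier $\tau^2+X(\eta)^2$, acting on functions in $L^2(\R^d)$ with frequencies in $\{|\eta|>1\}$. Since $\int_\R(\tau^2+X^2)^{-1}\dr\tau=\pi/X$, the operator $\mathcal K=AH^{-1/2}$ satisfies
\[
\|\mathcal K\|_\HS^2=\frac1{2\pi}\iint\|A(t)P_2(\tau^2+X^2)^{-1/2}\|_\HS^2\,\dr\tau\,\dr t=\frac12\int_\R\|AX^{-1/2}\|_\HS^2\,\dr t\,.
\]
It has at most $4\|\mathcal K\|_\HS^2$ singular values greater than $1/2$. Let $E'$ consist of those $u\in E$ for which $H^{1/2}u_2$ is orthogonal to the corresponding singular vectors. By \eqref{eq:HS3},
\begin{equation}\label{eq:codim}
\dim E-\dim E'\le8D+\frac4\pi\int V\,\dr x\,.
\end{equation}
For $u\in E'$ we have $\|Au_2\|^2=\|\mathcal KH^{1/2}u_2\|^2\le\frac14\|\partial_tu_2\|^2+\frac14\|Xu\|^2$. So for non-zero $u\in E'$, \eqref{eq:step1} gives
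\begin{equation}\label{eq:step2}
\|\partial_tu_1\|^2+\tfrac12\|\partial_tu_2\|^2<\|\phi Yu\|^2+2\|Au_1\|^2\,.
\end{equation}

We now apply Lemma~\ref{lem:osc}. Choose $J$ so that the support of $\psi$ lies in the interior of $J\times\R^n$. Take $\hh=L^2(\R^n)$, $\kk=\hh\oplus\hh\oplus(\hh\oplus\hh)$, and
\[
\Gamma(t)(p_1,p_2,p_3)=Y^{1/2}\phi\,p_1+Y^{1/2}\phi P_2\,p_2+\sqrt2\,(AY^{-1/2})^*p_3\,.
\]
To $u\in E'$ assign
\[
p=\bigl(\partial_tu_1+\tfrac12\partial_tu_2,\ \tfrac12\partial_tu_2,\ 0\bigr)\,.
\]
This map is injective, because $u$ has compact support. By \eqref{eq:support},
\[
\Gamma p=Y^{1/2}\phi\,\partial_tu=\partial_t(Y^{1/2}u)\,.
\]
Thus $w_p=Y^{1/2}u$, and $w_p(t_1)=0$. The integral $\int_J\|p\|^2\,\dr t$ equals the left-hand side of \eqref{eq:step2}. The first and third components of $\Gamma^*w_p$ are $\phi Yu$ and $\sqrt2Au_1$, so $\int_J\|\Gamma^*w_p\|^2\,\dr t$ is at least the right-hand side of \eqref{eq:step2}. Conditions \eqref{eq:oschyp} therefore hold. By \eqref{eq:HS0}--\eqref{eq:HS2},
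\[
\dim E'\le C_d\int\phi^2\,\dr x+\frac{50}{\pi}D+\frac2\pi\int V\,\dr x\,.
\]
Adding \eqref{eq:codim}, and using $8+50/\pi<24$ and $6/\pi<2$, we obtain \eqref{eq:second}.
\end{proof}

\section{Geometric notation for parallel sets}\label{sec:geometry}

Fix $L>0$, put $\theta:=1+1/d$, and divide $\Omega_L$ into the shells
\[
S_i:=\{x:\theta^iL<\delta(x)\le\theta^{i+1}L\}\,,\qquad i=0,1,2,\dots
\]
We shall use that $|\nabla\delta|\le1$ almost everywhere, that $\theta^d<\er$, and that $\theta^2\le9/4$.

However irregular $\Omega$ may be, the volumes of the shells cannot grow quickly. The next statement is a case of Kneser's lemma \cite{Kne}.

\begin{lem}\label{lem:kneser}
We have $|S_{i+1}|\le\theta^d|S_i|$, and hence $|S_i|\le\er^i|S_0|$, for all $i\ge0$.
\end{lem}

\begin{proof}
For each $x\in S_{i+1}$ choose a nearest point $z(x)$ of $\R^d\setminus\Omega$, and put
\[
f(x)=\theta^{-1}x+(1-\theta^{-1})z(x)\,.
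\]
Then $\delta(f(x))=\delta(x)/\theta$, so $f(x)\in S_i$. Adding $|x-z(x)|^2\le|x-z(x')|^2$ to the same inequality with $x$ and $x'$ exchanged gives $(z(x)-z(x'))\cdot(x-x')\ge0$. Therefore $|f(x)-f(x')|\ge|x-x'|/\theta$. Thus $S_{i+1}$ is the image of a subset of $S_i$ under a map with Lipschitz constant $\theta$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

By Lemma~\ref{lem:scaling} we may take $\lambda=1$. By the min-max principle there is a subspace $E\subset C_0^\infty(\Omega)$ of dimension $N_m(1;\Omega)$ such that
\begin{equation}\label{eq:neg}
\|\nabla^mu\|^2<\|u\|^2\qquad\text{for all }u\in E\setminus\{0\}\,.
\end{equation}
Intersecting $\Omega$ with a large ball does not affect $E$ and can only shrink the inner parallel sets. So we may assume that $\Omega$ is bounded. Set
\[
L:=\frac m{25}\,,\qquad R:=\frac m{10}\,,\qquad\epsilon:=\er^{-m/2}\,.
\]
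We need to show that $\dim E\le C_d|\Omega_L|$.

The assumption on $m$ gives $L\ge40\,d^{3/2}$ and $d\le m^{2/3}/100$. Since $\log m\le3m^{1/3}$,
\begin{equation}\label{eq:md}
m^d\le\er^{0.03m}\,.
\end{equation}
The unit ball contains a cube of side $2/\sqrt d$, so
\begin{equation}\label{eq:Cd}
C_d\ge(\pi\sqrt d)^{-d}\ge m^{-d}\ge3\epsilon\,.
\end{equation}

The first step compares the forms of order $m$ and of order one. Put
\[
F(u):=\sum_{j=0}^{m-2}\|\nabla^j(\Delta+1)u\|^2\,.
\]

\begin{lem}\label{lem:identity}
For every $u\in C_0^\infty(\R^d)$ we have $\|\nabla^mu\|^2-\|u\|^2\ge mQ(u)+F(u)$.
\end{lem}

\begin{proof}
Put $s=|\xi|^2$ in the identity
\[
s^m-1=m(s-1)+(s-1)^2\sum_{j=0}^{m-2}(m-1-j)s^j\,,
\]
and integrate against $|\widehat u|^2$.
\end{proof}

The extra term $F(u)$ forces $u$ to be very small in the layer $\{\delta<R\}$.

\begin{lem}\label{lem:flat}
For every $u\in C_0^\infty(\Omega)$,
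\[
I(u):=\int_{\{\delta<R\}}\bigl(|u|^2+|\nabla u|^2\bigr)\,\dr x\le\epsilon\left(\int\er^{-\delta}|u|^2\,\dr x+F(u)\right).
\]
\end{lem}

The proof is given in the next Section. The last Lemma shows that, once the layer is cut away, the volume of the single shell $S_0$ covers both error terms in Theorem~\ref{thm:second}.

\begin{lem}\label{lem:count}
Suppose that every non-zero element $v$ of a finite-dimensional subspace $\widetilde E\subset H^1(\R^d)$ vanishes on $\{\delta<9L/4\}$ and satisfies
\begin{equation}\label{eq:vhyp}
Q(v)<6\epsilon\int\er^{-\delta}|v|^2\,\dr x\,.
\end{equation}
Then $\dim\widetilde E\le C_d|\Omega_L|$.
\end{lem}

\begin{proof}
Let $\psi$ equal $0$ where $\delta\le\theta L$, equal $\pi/2$ where $\delta\ge\theta^2L$, and depend linearly on $\delta$ in between. Theorem~\ref{thm:second} applies with
\[
S=S_1\,,\qquad\beta=\frac{\pi d}{2L}\,,\qquad V=6\epsilon\,\er^{-\delta}\chi_{\Omega_L}\,.
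\]
We estimate the three terms in \eqref{eq:second}. The first is at most $C_d(|\Omega_L|-|S_0|)$. By Lemma~\ref{lem:kneser} and $L\ge40\,d^{3/2}$, the second is at most
\[
30\,\er\left(\frac{\pi d^{3/2}}{2L}\right)^{3/2}C_d|S_0|\le30\,\er\left(\frac{\pi}{80}\right)^{3/2}C_d|S_0|\le\frac23\,C_d|S_0|\,,
\]
as $30\,\er\,(\pi/80)^{3/2}\approx0.635$. For the third we use Lemma~\ref{lem:kneser}, the inequality $\theta^i\ge1+i/d$, and \eqref{eq:Cd}:
\[
2\int V\,\dr x\le12\,\epsilon\,|S_0|\,\er^{-L}\sum_{i\ge0}\er^{i(1-L/d)}\le\epsilon|S_0|\le\frac13\,C_d|S_0|\,.
\]
The three bounds add up to $C_d|\Omega_L|$.
\end{proof}

We can now finish the proof. Let $\zeta=\min\{1,(\delta-R+1)_+\}$. For a non-zero $u\in E$ put $v=\zeta u$. Since $R-1\ge9L/4$, the function $v$ vanishes on $\{\delta<9L/4\}$. It coincides with $u$ on $\{\delta\ge R\}$, and $|\nabla v|^2\le2|\nabla u|^2+2|u|^2$. Hence
\begin{equation}\label{eq:cut}
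Q(v)\le Q(u)+3I(u)\,,\qquad\int\er^{-\delta}|u|^2\,\dr x\le\int\er^{-\delta}|v|^2\,\dr x+I(u)\,.
\end{equation}
The second inequality and Lemma~\ref{lem:flat} give, as $\epsilon\le1/2$,
\[
I(u)\le2\epsilon\left(\int\er^{-\delta}|v|^2\,\dr x+F(u)\right).
\]
By \eqref{eq:neg} and Lemma~\ref{lem:identity}, $Q(u)<-F(u)/m$. The first inequality in \eqref{eq:cut} now yields
\[
Q(v)<6\epsilon\int\er^{-\delta}|v|^2\,\dr x+\left(6\epsilon-\frac1m\right)F(u)\,.
\]
Since $6\epsilon<1/m$, this implies \eqref{eq:vhyp}. In particular $v\ne0$, so $\widetilde E=\zeta E$ has the same dimension as $E$. By Lemma~\ref{lem:count}, $\dim E\le C_d|\Omega_L|$, and the Theorem is proved.\qed

\begin{remark}
Lemma~\ref{lem:count} needs a layer of width at least a fixed multiple of $d^{3/2}$, while Lemma~\ref{lem:flat} supplies one of width proportional to $m$. This is the source of the condition on $m$, and the reason why the argument does not reach $m=1$ or $m=2$.
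\end{remark}

\section{Proofs of Lemmas}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:HS}]
Suppose that an operator has kernel $(2\pi)^{-n/2}\widehat g(\eta'-\eta)K(\eta',\eta)$ on the Fourier side. The square of its Hilbert--Schmidt norm is
\begin{equation}\label{eq:kernel}
(2\pi)^{-n}\int|\widehat g(q)|^2\int|K(\eta+q,\eta)|^2\,\dr\eta\,\dr q\,.
\end{equation}
Since $\int Y\,\dr\eta=\omega_d/2$, this gives \eqref{eq:HS0}.

For $Y^{1/2}\phi P_2$ we use \eqref{eq:kernel} with $g=\phi(t,\cdot)$. For $TY^{-1/2}$ and $TX^{-1/2}$ we use it with $g=1-\sigma(t,\cdot)$, since then $T=Yg-gY$. The inner integrals depend only on $|q|$ and are equal, respectively, to
\begin{gather*}
\Phi_1(q)=\int_{|\eta+q|>1}Y(\eta)\,\dr\eta\,,\qquad
\Phi_2(q)=\int_{|\eta|<1}\frac{(Y(\eta+q)-Y(\eta))^2}{Y(\eta)}\,\dr\eta\,,\\
\Phi_3(q)=\int_{|\eta|>1}\frac{Y(\eta+q)^2}{X(\eta)}\,\dr\eta\,.
\end{gather*}

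\emph{Step 1.} We claim that
\begin{equation}\label{eq:Phi}
(2\pi)^{-n}\Phi_i(q)\le2c_i\,C_d\,d^{3/4}|q|^{3/2}\,,\qquad(c_1,c_2,c_3)=(1,12,2)\,.
\end{equation}
First let $n=1$ and $q>0$. In $\Phi_1$ we have $\eta=1-s$ with $0<s<q$, so
\[
\Phi_1(q)\le\int_0^q\sqrt{2s}\,\dr s\le q^{3/2}\,.
\]
In $\Phi_3$ we have $\eta=-1-s$ with $0<s<q$, so
\[
\Phi_3(q)\le\int_0^q\frac{2(q-s)}{\sqrt{2s}}\,\dr s\le2q^{3/2}\,.
\]
For $\Phi_2$ put $a=2q$. Since $Y^2$ has Lipschitz constant $2$, the numerator is at most $\min\{a,a^2/Y(\eta)^2\}$. The substitution $\eta=\cos\vartheta$ gives
\[
\Phi_2(q)\le2\int_0^{\pi/2}\min\{a,a^2/\sin^2\vartheta\}\,\dr\vartheta\,.
\]
The right-hand side equals $4a\int_0^{\sqrt a}\sqrt{1-s^2}\,\dr s$ if $a\le1$, and $\pi a$ otherwise. In both cases it is at most $4a^{3/2}\le12q^{3/2}$. Thus $\Phi_i(q)\le c_i|q|^{3/2}$ when $n=1$.

For general $n$ write $\eta=sq/|q|+\eta^\perp$ with $\eta^\perp\perp q$, and integrate in $s$ first. Only $|\eta^\perp|<1$ contributes. Rescaling $s$ by $\rho=(1-|\eta^\perp|^2)^{1/2}$, we see from the case $n=1$ that the integral in $s$ is at most $c_i\rho^2(|q|/\rho)^{3/2}$. The integral of $\rho^{1/2}$ over the unit ball of $\R^{d-2}$ (equal to $1$ if $d=2$) is, in terms of Euler's gamma function,
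\[
\frac{\pi^{d/2-1}\Gamma(5/4)}{\Gamma(d/2+1/4)}=\frac{\omega_d}{\pi}\cdot\frac{\Gamma(5/4)\,\Gamma(d/2+1)}{\Gamma(d/2+1/4)}\le\frac{\omega_d}{\pi}\,d^{3/4}\,.
\]
Here we used $\Gamma(5/4)<1$ and $\Gamma(s+3/4)\le s^{3/4}\Gamma(s)$, which follow from logarithmic convexity. As $(2\pi)^{-n}\omega_d/\pi=2C_d$, this proves \eqref{eq:Phi}.

\emph{Step 2.} Let $g$ be either $\phi$ or $1-\sigma$, now regarded as a function on $\R^d$. It has compact support, takes values in $[0,1]$, and satisfies $|\nabla g|\le\beta\chi_S$. We claim that
\begin{equation}\label{eq:frac}
\int_{\R^d}|\xi|^{3/2}|\widehat g(\xi)|^2\,\dr\xi\le\tfrac54\,\beta^{3/2}|S|\,.
\end{equation}
For $s>0$, let $h$ be a centred Gaussian vector in $\R^d$ with covariance $2s$ times the identity. Then
\[
\Psi(s):=\int\bigl(1-\er^{-s|\xi|^2}\bigr)|\widehat g|^2\,\dr\xi=\tfrac12\,\mathbb E\,\|g(\cdot+h)-g\|^2\,.
\]
The first expression is at most $s\|\nabla g\|^2\le s\beta^2|S|$. Since $|g(\cdot+h)-g|\le1$, the second is at most
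\[
\tfrac12\,\mathbb E\int|g(x+h)-g(x)|\,\dr x\le\tfrac12\int\mathbb E\,|h\cdot\nabla g|\,\dr x\le\sqrt{s/\pi}\;\beta|S|\,.
\]
We use the first bound for $s<1/(\pi\beta^2)$ and the second for larger $s$, and obtain
\[
\tfrac43\,\Gamma(1/4)\int|\xi|^{3/2}|\widehat g|^2\,\dr\xi=\int_0^\infty\Psi(s)\,s^{-7/4}\,\dr s\le8\pi^{-1/4}\beta^{3/2}|S|\,.
\]
Since $6\pi^{-1/4}/\Gamma(1/4)\approx1.243$, this proves \eqref{eq:frac}.

Insert \eqref{eq:Phi} into \eqref{eq:kernel} and integrate in $t$. Plancherel's theorem in $t$, the inequality $|\eta|\le|\xi|$, and \eqref{eq:frac} give the bounds $2c_iD$. These are the terms $2D$, $24D$ and $4D$ in \eqref{eq:HS1}--\eqref{eq:HS3}.

\emph{Step 3.} The second component of $A$ contributes to \eqref{eq:HS2} and \eqref{eq:HS3} the quantity $2\int V\,\dr x$ multiplied, respectively, by
\[
(2\pi)^{-n}\int_{|\eta|<1}\frac{\dr\eta}{Y}\qquad\text{and}\qquad(2\pi)^{-n}\int_{1<|\eta|^2<2}\frac{\dr\eta}{X}\,.
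\]
The unit sphere of $\R^n$ has area at most $n2^n$. In polar coordinates, the first factor is therefore at most $n\pi^{-n}\cdot\pi/2\le1/2$, and the second is at most $n\pi^{-n}2^{(n-1)/2}\le1/\pi$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flat}]
Put $a_j=\int\er^{-\delta}|\nabla^ju|^2\,\dr x$ and $f_j=\|\nabla^j(\Delta+1)u\|$. We integrate by parts in $a_{j+1}$, write $-\Delta u=u-(\Delta+1)u$, and use $|\nabla\er^{-\delta}|\le\er^{-\delta}\le1$. This gives
\[
a_{j+1}\le a_j+a_j^{1/2}f_j+(a_ja_{j+1})^{1/2}\,,
\]
and hence $a_{j+1}\le4a_j+f_j^2$. By induction, $a_j\le4^j(a_0+F(u))$ for $j\le m-1$. With $Z:=\sum_{j=0}^{m-1}|\nabla^ju|^2$ we thus have
\begin{equation}\label{eq:weighted}
\int\er^{-\delta}Z\,\dr x\le4^m\bigl(a_0+F(u)\bigr)\,.
\end{equation}

Let $\ell=m-1-d$. Apply the elementary inequality $|g(0)|^2\le2\int_0^1(|g|^2+|g'|^2)\,\dr s$ in each of the $d$ variables to the components of $\nabla^\ell u$. For every $x'\in\R^d$ we get
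\begin{equation}\label{eq:sobolev}
|\nabla^\ell u(x')|^2\le2^d\int_{x'+[0,1]^d}Z\,\dr x\,.
\end{equation}

Suppose that $\delta(x)<R$, and let $z$ be a point of $\R^d\setminus\Omega$ nearest to $x$. All derivatives of $u$ vanish at $z$. Taylor's formula on the segment $[z,x]$, together with $R\le\ell$, shows that both $|u(x)|$ and $|\nabla u(x)|$ are at most
\[
\Theta\max_{[z,x]}|\nabla^\ell u|\,,\qquad\text{where }\Theta:=\frac{R^{\ell-1}}{(\ell-1)!}\,.
\]
Since $\sqrt d\le R$, \eqref{eq:sobolev} implies
\[
|u(x)|^2+|\nabla u(x)|^2\le2^{d+1}\Theta^2\int_{|x'-x|<2R}Z(x')\,\dr x'\,.
\]
The ball on the right has volume at most $(4R)^d$, and $\delta<3R$ on it. Integrating over $\{\delta<R\}$ and using \eqref{eq:weighted}, we obtain
\[
I(u)\le2^{d+1}(4R)^d\,\Theta^2\,\er^{3R}\,4^m\bigl(a_0+F(u)\bigr)\,.
\]

It remains to estimate the constant. By \eqref{eq:md}, $2^{d+1}(4R)^d\le2m^d\le\er^{0.04m}$. Since $\ell-1\ge0.99m$,
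\[
\Theta\le\left(\frac{\er R}{\ell-1}\right)^{\ell-1}\le\left(\frac{\er}{9.9}\right)^{0.99m}\le\er^{-1.27m}\,.
\]
Finally, $\er^{3R}4^m\le\er^{1.69m}$. The product is at most $\er^{-0.81m}<\epsilon$.
\end{proof}

\end{document}
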